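# Regularity, uniqueness and numerical approximation for non-Markovian systems of quadratic BSDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study systems of backward stochastic differential equations with a quadratic generator of Bensoussan–Frehse type, such as those of Nash equilibria and of Radner equilibria in incomplete markets. No Markov structure, ellipticity or smallness is assumed. We prove that there is exactly one bounded solution on any time interval, provided the data are bounded and depend uniformly continuously on the Brownian increments. A conditional bound on the Malliavin derivative of the data makes $Z$ bounded. With a second derivative, $Z$ is Hölder continuous in $L^p$ and an explicit scheme converges with order $1/2$. An example with infinitely many solutions shows that moment bounds on Malliavin derivatives cannot replace our hypothesis. The main tool is a hole-filling inequality in the time variable.

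## 1. Introduction

Let $W$ be a $d$-dimensional Brownian motion. This paper concerns the system of backward stochastic differential equations (BSDEs)

$$
Y_t=\xi+\int_t^T f(r,Y_r,Z_r)\,dr-\int_t^T Z_r\,dW_r,\qquad 0\le t\le T. \tag{1.1}
$$

Here $Y$ takes values in $\mathbb R^n$, and $Z$ is an $n\times d$ matrix with rows $Z^1,\dots,Z^n$. The terminal value $\xi$ and the generator $f$ are random, and $f$ may grow quadratically in $z$.

Pardoux and Peng [22] solved (1.1) for Lipschitz generators, and Kobylanski [19] treated quadratic generators when $n=1$. The quadratic case with $n>1$ was posed as an open problem by Peng [23]. Frei and dos Reis [8] showed that a solution need not exist, so some structure is necessary. The structure met in stochastic differential games and equilibrium theory was identified by Bensoussan and Frehse [1]. It consists of the growth condition

$$
|f^i(t,y,z)|\le K\Big(1+|z^i|\,|z|+\sum_{j<i}|z^j|^2\Big), \tag{1.2}
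$$

together with a condition that bounds $Y$ a priori. When the data are functions of the current state of a uniformly elliptic diffusion, such systems were solved in [1] and, in greater generality, by Xing and Žitković [27]. Both works rest on Hölder estimates for the associated parabolic system.

For general random data, well-posedness has required further restrictions. One group of results assumes that the terminal value, the time horizon or a BMO norm is small (Tevzadze [24], Kupper, Luo and Tangpi [20], Harter and Richou [10], Kardaras, Xing and Žitković [16]). Another assumes a diagonal, triangular or other special form of the generator (Cheridito and Nam [5], Hu and Tang [12], Jackson and Žitković [15], Jackson [14], Fan, Hu and Tang [7]). A recent preprint of Wang [25] addresses existence and generic uniqueness for a particular two-player game. To our knowledge, uniqueness and regularity under (1.2) have remained open outside the Markovian setting, even for smooth data.

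The same gap affects numerical schemes, whose convergence depends on the regularity of $Z$ (Zhang [28], Bouchard and Touzi [2]). For Lipschitz generators, Hu, Nualart and Song [11] dispensed with the forward diffusion. They used the identity $Z_t=D_tY_t$, where $D$ is the Malliavin derivative, to prove

$$
\mathbb E|Z_t-Z_s|^p\le C|t-s|^{p/2}. \tag{1.3}
$$

Scalar quadratic equations are treated in [13] and [4]. For quadratic systems, $DY$ solves a linear system whose coefficients are of size $1+|Z|$. These are only known to lie in BMO, and such linear systems can be ill posed [14, 15]. They are well posed if the BMO norm is small on short time intervals, but this smallness has been the missing estimate.

Our purpose is to prove that estimate for data of arbitrary size. We assume that resampling $W$ on a time interval of length $\delta$ changes the data by at most $\varrho(\delta)$ in conditional mean square, where $\varrho(0+)=0$. This covers uniformly continuous functionals of the path of a diffusion, which may be degenerate. Under this assumption we show that (1.1) has a unique bounded solution, that the solution is stable, and that

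$$
\mathbb E\Big(\int_t^s|Z_r|^2dr\,\Big|\,\mathcal F_t\Big)\le C\big(\varrho(s-t)^2+s-t\big) \tag{1.4}
$$

(Theorem 2.6). In particular, for a deterministic generator,

$$
\sup_\theta\big\|\mathbb E(|D_\theta\xi|^2\mid\mathcal F_\theta)\big\|_\infty<\infty\quad\Longrightarrow\quad Z\text{ is bounded}. \tag{1.5}
$$

We then extend (1.3) to quadratic systems and obtain an explicit scheme of order $1/2$.

The conditional form of the hypothesis matters. We exhibit a bounded terminal value, with Malliavin derivatives of all orders in every $L^p$, for which the two-agent equilibrium system of [16] has infinitely many bounded solutions. So the moment assumptions of [11] do not suffice for quadratic systems.

The idea of the proof is as follows. Suppose that regularity holds after a time $t^*$, and look at $Y$ at times approaching $t^*$ on widely separated scales. The later value hardly depends on the increments that determine the earlier one, so successive values are almost independent. The total energy of $Y$ is bounded, so two successive values are almost equal. They are therefore almost deterministic, and a Caccioppoli inequality then shows that little energy is spent near $t^*$.

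Several ingredients are borrowed. The Lyapunov function is that of [1], and the condition bounding $Y$ follows [27]. Resampling is the decoupling of Geiss and Ylinen [9], and the local existence argument is that of [24]. The iteration has the form of Widman's hole-filling [26]. What is new is its use across time scales, with regularity at later times taking the place of ellipticity. Our constants come from a continuation argument, and we obtain no useful bound on their size.

Section 2 contains the main theorem and examples. Section 3 proves (1.3), and Section 4 analyzes the scheme. The example of nonuniqueness is in Section 5.

## 2. Well-posedness of quadratic systems

### 2.1. Notations and preliminaries

We take $W$ to be the coordinate process on the Wiener space, with its completed filtration $\{\mathcal F_t\}$. We write $|\cdot|$ for the Euclidean norm of vectors and matrices, and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. We also write $\mathbb E_t=\mathbb E(\cdot\mid\mathcal F_t)$ and $\operatorname{Var}_t(F)=\mathbb E_t|F-\mathbb E_tF|^2$. For the Malliavin calculus and the spaces $\mathbb D^{k,p}$ see [21]. The *energy* of a process $Z$ on $[r,s]$ is its squared BMO norm,

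$$
\mathcal E_Z[r,s]=\sup_{r\le t\le s}\Big\|\mathbb E_t\int_t^s|Z_u|^2du\Big\|_\infty .
$$

Let $W'$ be an independent copy of $W$ on the product of two Wiener spaces. Adding $W'$ to the filtration does not change conditional expectations of functionals of $W$, so we keep the symbol $\mathbb E_t$. For $0\le a<b\le T$, let $W^{ab}$ be the Brownian motion with the increments of $W'$ on $(a,b]$ and those of $W$ elsewhere. For a random variable or process $F=F(W)$, put $F^{ab}=F(W^{ab})$.

We use three elementary facts about this operation (see [9]).

First, suppose that $(Y,Z)$ solves (1.1) on $[s,T]$ with $s\ge b$. Then $(Y^{ab},Z^{ab})$ solves (1.1) on $[s,T]$ with data $(\xi^{ab},f^{ab})$ and the *same* Brownian motion. It has the same bounds and the same energies as $(Y,Z)$.

Second, given the past up to time $a$, the variable $\mathbb E_b(F^{ab})=(\mathbb E_bF)^{ab}$ is an independent copy of $\mathbb E_bF$. Hence

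$$
2\operatorname{Var}_a(\mathbb E_bF)\le \mathbb E_a|F-F^{ab}|^2. \tag{2.1}
$$

Third, for $F\in\mathbb D^{1,q}$ with $q\ge2$,

$$
\mathbb E_a|F-F^{ab}|^2\le2\int_a^b\mathbb E_a|D_\theta F|^2d\theta,\qquad
\|F-F^{ab}\|_q^2\le C_q\int_a^b\|D_\theta F\|_q^2\,d\theta. \tag{2.2}
$$

To see this, let $\mathcal G$ be generated by the increments of $W$ outside $(a,b]$. Given $\mathcal G$, the variables $F$ and $F^{ab}$ are independent with the same law. The Clark–Ocone formula gives $F-\mathbb E(F\mid\mathcal G)=\int_a^b\mathbb E(D_\theta F\mid\mathcal G\vee\mathcal F_\theta)\,dW_\theta$. Now apply the Itô isometry and the Burkholder–Davis–Gundy inequality.

### 2.2. Estimates on the solutions

**Definition 2.1.** A *bounded solution* on $[t_0,T]$ is a pair $(Y,Z)$ satisfying (1.1) on that interval, where $Y$ is continuous, adapted and bounded, and $Z$ is progressively measurable with $\int_{t_0}^T|Z_r|^2dr<\infty$ a.s.

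**Assumption 2.1.** The terminal value $\xi$ is bounded, $f$ is progressively measurable, and the following conditions hold. In (i), (ii) and (iv), $y$ and $y'$ range over a ball of arbitrary radius, and $K$, $\kappa$, $\varrho$ may depend on that radius.

(i) There is a constant $K$ such that

$$
|f(t,y,z)-f(t,y',z')|\le K(1+|z|^2+|z'|^2)|y-y'|+K(1+|z|+|z'|)|z-z'| .
$$

(ii) There is a nondecreasing function $\kappa$, with $\kappa(r)/r^2\to0$ as $r\to\infty$, such that for every $i$

$$
|f^i(t,y,z)|\le Q^i(z)+\kappa(|z|),\qquad Q^i(z):=K\Big(|z^i||z|+\sum_{j<i}|z^j|^2\Big).
$$

(iii) There are a constant $K_0$ and finitely many vectors $v_k\in\mathbb R^n$, with $\max_kv_k\cdot y>0$ for all $y\ne0$, such that for all $y,z,k$

$$
v_k\cdot f(t,y,z)\le K_0\big(1+|y|+|v_k^\top z|(1+|z|)\big).
$$

(iv) There is a nondecreasing function $\varrho$ with $\varrho(0+)=0$ and the following property. For all $0\le a<b\le T$ there is a random variable $\eta\ge0$ with $\mathbb E_a\eta^2\le\varrho(b-a)^2$ such that

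$$
|\xi-\xi^{ab}|\le\eta,\qquad |f(t,y,z)-f^{ab}(t,y,z)|\le\eta\,(1+|z|^2)\quad\text{for } t\ge b.
$$

Conditions (i), (iii) and (iv) are preserved by linear changes of coordinates in $\mathbb R^n$. It is therefore enough that (ii) hold in some linear coordinates.

The first lemma is the construction of Bensoussan and Frehse [1]. We include a proof because we need the function to vanish at its minimum.

**Lemma 2.2.** *For all $K,R>0$ there is a smooth function $h\ge0$ on $\mathbb R^n$, with $h(0)=0$, such that for $|y|\le R$ and all $z$*

$$
\tfrac12\sum_{i,j}\partial_{ij}h(y)\,z^i\cdot z^j-\sum_i|\partial_ih(y)|\,Q^i(z)\ge|z|^2 .
$$

*Proof.* For smooth $g$ put

$$
\mathcal Ag=\tfrac12\sum_{i,j}\partial_{ij}g\,z^i\cdot z^j-\sum_i|\partial_ig|\,Q^i(z)-K|z|\,\Big|\sum_i\partial_ig\,z^i\Big| .
$$

By downward induction on $k$ we construct smooth functions $g_k\ge0$ of $(y^k,\dots,y^n)$, minimal at the origin, such that for $|y|\le R$

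$$
\mathcal Ag_k\ge(2K^2+1)\sum_{j\ge k}|z^j|^2-C_k\sum_{j<k}|z^j|^2 .
$$

Start with $g_{n+1}=0$ and $C_{n+1}=0$. Given $g_{k+1}$, let $\phi=\cosh(\alpha y^k)+g_{k+1}$, where $\alpha^2=2(C_{k+1}+2K^2+1)$. Put $w=\sum_i\partial_i\phi\,z^i$ and $w'=\sum_i\partial_ig_{k+1}\,z^i$. Then $|\partial_k\phi|\,|z^k|=|w-w'|\le|w|+|w'|$, and so

$$
e^{-\phi}\mathcal Ae^{\phi}\ge\tfrac12\alpha^2|z^k|^2+\mathcal Ag_{k+1}+\tfrac12|w|^2-2K|z||w|-K\alpha\sinh(\alpha R)\sum_{j<k}|z^j|^2 .
$$

Since $\frac12|w|^2-2K|z||w|\ge-2K^2|z|^2$, the right side is at least $\sum_{j\ge k}|z^j|^2-C\sum_{j<k}|z^j|^2$. On the ball, $e^\phi$ is bounded and at least $1$. Thus $g_k=(2K^2+1)e^\phi$ has the required properties. Finally take $h=g_1-g_1(0)$. ∎

The next lemma bounds $Y$ and gives a Caccioppoli inequality.

**Lemma 2.3.** *Assume (ii) and (iii), and let $\xi$ be bounded. There are constants $M\ge\|\xi\|_\infty$ and $\Lambda$ such that every bounded solution, on any interval $[t_0,T]$, satisfies $|Y|\le M$ and*

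$$
\mathbb E_t\int_t^r|Z_u|^2du\le\Lambda\big(\operatorname{Var}_t(Y_r)+r-t\big),\qquad t_0\le t\le r\le T. \tag{2.3}
$$

*The constant $M$ depends only on $T$, $K_0$, the vectors $v_k$ and a bound for $|\xi|$.*

*Proof.* Let $M'$ be any bound for $|Y|$, and take $h$ from Lemma 2.2 with $R=2M'$. Since $\kappa(r)=o(r^2)$, for $|y|,|c|\le M'$ we have

$$
\tfrac12\sum_{i,j}\partial_{ij}h(y-c)\,z^i\cdot z^j-\sum_i\partial_ih(y-c)f^i(u,y,z)\ge\tfrac12|z|^2-C .
$$

Apply Itô's formula to $h(Y_u-c)$ on $[t,r]$ with $c=\mathbb E_tY_r$. After localization, and because $h\ge0$, we obtain

$$
\tfrac12\,\mathbb E_t\int_t^r|Z_u|^2du\le\mathbb E_th(Y_r-c)+C(r-t).
$$

On the ball, $h(y)\le C|y|^2$. This proves (2.3) with a constant depending on $M'$. In particular $Z$ has finite energy.

Fix $v=v_k$. Choose a progressively measurable $\beta$ with $|\beta|\le K_0(1+|Z|)$ and $v^\top Z\beta=K_0|v^\top Z|(1+|Z|)$. Since $\beta$ has finite energy, the stochastic exponential of $\int\beta\,dW$ is the density of a probability measure [18, Theorem 2.3]. By (iii), under this measure $v\cdot Y_t+K_0\int_{t_0}^t(1+|Y_r|)\,dr$ is a bounded local submartingale. With $m(t)=\sup_{r\ge t}\|Y_r\|_\infty$, it follows that

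$$
v\cdot Y_t\le|v|\,\|\xi\|_\infty+K_0\int_t^T(1+m(r))\,dr .
$$

We have $|y|\le C\max_kv_k\cdot y$, so Gronwall's lemma gives $|Y|\le M$. Now repeat the first part with $M'=M$. ∎

From now on, $K$, $\kappa$ and $\varrho$ refer to the ball of radius $M+1$. A constant is called *structural* if it depends only on $n,d,T,M,K,\kappa,\varrho$. In the rest of this section all constants are structural. By (ii), $|f|\le C(1+|z|^2)$ on this ball.

The following stability estimate on intervals of small energy is standard. It holds in the filtration of $(W,W')$.

**Lemma 2.4.** *There are constants $\varepsilon_0>0$ and $C_0$ with the following property. Let $(Y,Z)$ and $(Y',Z')$ solve BSDEs driven by $W$ on $[r,s]$, with generators $f$ and $f'$, and let $|Y|,|Y'|\le M$. Suppose that $f$ satisfies (i), and that $|f-f'|\le\eta(1+|z|^2)$ for $|y|\le M$, where $\eta\in L^2$. If $s-r$, $\mathcal E_Z[r,s]$ and $\mathcal E_{Z'}[r,s]$ are at most $\varepsilon_0$, then*

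$$
\mathbb E_r\Big(\sup_{r\le u\le s}|Y_u-Y_u'|^2+\int_r^s|Z_u-Z_u'|^2du\Big)\le C_0\,\mathbb E_r\big(|Y_s-Y_s'|^2+\eta^2\big).
$$

*Proof.* Write $\delta Y=Y-Y'$, $\delta Z=Z-Z'$ and $A_u=\int_r^u(1+|Z_t|^2+|Z'_t|^2)\,dt$. The generators are adapted, so at time $u$ we may replace $\eta$ by $\eta_u=\mathbb E_u\eta$. By (i) and Young's inequality,

$$
2\,\delta Y_u\cdot\big(f(u,Y_u,Z_u)-f'(u,Y_u',Z_u')\big)\le\tfrac12|\delta Z_u|^2+C\,\Phi_u\frac{dA_u}{du},
$$

where $\Phi_u=\sup_{r\le t\le u}(|\delta Y_t|^2+\eta_t^2)$. Let $S$ be the left side of the inequality to be proved. Itô's formula for $|\delta Y|^2$ and the Burkholder–Davis–Gundy inequality give

$$
S\le C\,\mathbb E_r\Big(|\delta Y_s|^2+\int_r^s\Phi_u\,dA_u\Big).
$$

The process $\Phi$ is adapted and nondecreasing, and $\mathbb E_u(A_s-A_u)\le3\varepsilon_0$. Hence

$$
\mathbb E_r\int_r^s\Phi_u\,dA_u=\mathbb E_r\Big(\Phi_rA_s+\int_r^s(A_s-A_u)\,d\Phi_u\Big)\le3\varepsilon_0\,\mathbb E_r\Phi_s\le3\varepsilon_0\big(S+4\,\mathbb E_r\eta^2\big),
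$$

by Doob's inequality. As $S$ is bounded, the term $S$ can be absorbed when $\varepsilon_0$ is small. ∎

The last lemma is the hole-filling inequality. Its point is that the variance on the right side concerns the *later* value $Y_s$.

**Lemma 2.5.** *There is a constant $\vartheta<1$ such that every bounded solution on $[t_0,T]$ satisfies, for $t_0\le t\le r\le s\le T$,*

$$
\mathbb E_t\int_t^r|Z_u|^2du\le\vartheta\,\mathbb E_t\int_t^s|Z_u|^2du+\operatorname{Var}_t(\mathbb E_rY_s)+(s-t). \tag{2.4}
$$

*Proof.* The quantity $|Y_r-\mathbb E_rY_s|$ is at most $2M$. By the equation, it is also at most $C\,\mathbb E_r\int_r^s(1+|Z_u|^2)\,du$. Multiplying the two bounds gives

$$
|Y_r-\mathbb E_rY_s|^2\le C\,\mathbb E_r\int_r^s(1+|Z_u|^2)\,du .
$$

Moreover,

$$
\operatorname{Var}_t(Y_r)\le2\operatorname{Var}_t(\mathbb E_rY_s)+2\,\mathbb E_t|Y_r-\mathbb E_rY_s|^2 .
$$

Put $e(r)=\mathbb E_t\int_t^r|Z_u|^2du$. Then (2.3) yields

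$$
e(r)\le C_1\big(e(s)-e(r)+\operatorname{Var}_t(\mathbb E_rY_s)+s-t\big).
$$

Add $C_1e(r)$ to both sides and take $\vartheta=C_1/(1+C_1)$. ∎

### 2.3. Existence, uniqueness and regularity

We can now state the main result of the paper.

**Theorem 2.6.** *Let Assumption 2.1 hold.*

*(a) Equation (1.1) has exactly one bounded solution $(Y,Z)$ on $[0,T]$.*

*(b) Estimate (1.4) holds for $0\le t\le s\le T$, with a structural constant $C$. If $\varrho(\delta)\le L\sqrt\delta$ for all $\delta$, then $|Z|^2\le C(L^2+1)$, $dt\times P$ a.e.*

*(c) Let $(Y',Z')$ be the solution for other data $(\xi',f')$ that satisfy Assumption 2.1 with the same constants. If $|\xi-\xi'|\le\eta$ and $|f-f'|\le\eta(1+|z|^2)$ for $|y|\le M$, then*

$$
\mathbb E_t\Big(\sup_{t\le u\le T}|Y_u-Y_u'|^2+\int_t^T|Z_u-Z_u'|^2du\Big)\le C\,\mathbb E_t\eta^2 .
$$

The theorem rests on the following a priori estimate.

**Proposition 2.7.** *Let Assumption 2.1 hold. There are structural constants $\delta>0$ and $C$ such that every bounded solution, on any interval $[t_0,T]$, satisfies*

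$$
\mathcal E_Z[r,s]\le\varepsilon_0\qquad\text{for }t_0\le r\le s\le T,\ \ s-r\le\delta, \tag{2.5}
$$

$$
\operatorname{Var}_a(\mathbb E_bY_s)\le C\varrho(b-a)^2\qquad\text{for }0\le a<b\le s,\ \ t_0\le s\le T. \tag{2.6}
$$

*Proof.* Consider all data with the given structural constants, all $t_0$, and all bounded solutions on $[t_0,T]$. Call $\sigma\in[0,T]$ *good* if there is one $\delta\in(0,\varepsilon_0]$ such that all these solutions satisfy (2.5) whenever $r\ge\sigma$. If $\sigma$ is good, so is every later time. We must show that $0$ is good.

*Step 1. If $\sigma$ is good, then (2.6) holds for $s\ge\sigma$ with a constant $C_\sigma$.*

Divide $[s,T]$ into at most $T/\delta+1$ intervals of length at most $\delta$. On each of them, Lemma 2.4 applies to $(Y,Z)$ and $(Y^{ab},Z^{ab})$, with $\eta$ as in (iv). Going backward from $T$ we get

$$
\mathbb E_a|Y_s-Y_s^{ab}|^2\le C_\sigma\,\mathbb E_a\eta^2\le C_\sigma\varrho(b-a)^2 .
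$$

The claim follows from (2.1).

*Step 2. Times close to $T$ are good.*

By (2.3), (2.1) and (iv), $\mathbb E_t\int_t^T|Z_u|^2du\le\Lambda(\varrho(T-t)^2+T-t)$. The right side tends to $0$ as $t\uparrow T$. Hence the infimum $t^*$ of the good times satisfies $t^*<T$.

*Step 3. The energy is small near $t^*$.*

By (2.3), $\mathcal E_Z[t_0,T]\le B:=\Lambda(M^2+T)$. Choose $N$ with $\vartheta^NB\le\varepsilon_0/2$, and put $\gamma=(1-\vartheta)\varepsilon_0/4$.

We choose $\delta_0>\delta_1>\dots>\delta_N>0$ in turn, and write $s_j=t^*+\delta_j$. First let $\delta_0=\min(\gamma/2,T-t^*)$. Once $\delta_j$ is chosen, the time $s_j$ is good, so the constant $C_{s_j}$ of Step 1 is defined. Since $\varrho(0+)=0$, we can choose $\delta_{j+1}<\delta_j$ with

$$
C_{s_j}\,\varrho(2\delta_{j+1})^2\le\gamma .
$$

None of these choices depends on the solution.

Let $t\ge t_0$ lie in $[t^*-\delta_N,s_N)$, and put $e_j=\mathbb E_t\int_t^{s_j}|Z_u|^2du$. We have $s_j-t\le2\delta_j\le\gamma$ for every $j$. Apply (2.4) with $r=s_{j+1}$ and $s=s_j$. Bound the variance by Step 1, with $a=t$ and $b=s_{j+1}$. The result is

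$$
e_{j+1}\le\vartheta e_j+C_{s_j}\varrho(2\delta_{j+1})^2+\gamma\le\vartheta e_j+2\gamma .
$$

Therefore $e_N\le\vartheta^NB+2\gamma/(1-\vartheta)\le\varepsilon_0$. Thus the energy on $[t^*-\delta_N,t^*+\delta_N]\cap[t_0,T]$ is at most $\varepsilon_0$.

*Step 4. Conclusion.*

The time $t^*+\delta_N/2$ is good. Consider an interval of length at most $\delta_N/2$ that starts at or after $t^*-\delta_N$. Either it is covered by Step 3, or it starts after $t^*+\delta_N/2$. So $\max(t^*-\delta_N,0)$ is good. By the definition of $t^*$, this forces $t^*=0$, and $0$ is good. This proves (2.5), and Step 1 gives (2.6). ∎

*Proof of Theorem 2.6.* Take any two bounded solutions as in (c). By (2.5), we can apply Lemma 2.4 on a structural number of consecutive intervals covering $[t,T]$. This proves the estimate in (c). The case $\eta=0$ gives uniqueness.

For existence, suppose that we have a bounded solution on $[s,T]$, where $0<s\le T$. For $s=T$ this is trivial. Put $\zeta=Y_s$. By Lemma 2.3 and (2.6),

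$$
|\zeta|\le M,\qquad \operatorname{Var}_t(\zeta)\le C\varrho(s-t)^2\quad\text{for }t<s.
$$

Let $0<\tau\le\varepsilon\le1$ and $I=[(s-\tau)^+,s]$. Consider the pairs $(y,z)$ on $I$ with $y$ continuous and adapted, $|y|\le M+1$ and $\mathcal E_z(I)\le\varepsilon$. They form a complete metric space for the norm $\sup_t\|y_t\|_\infty+\mathcal E_z(I)^{1/2}$. Map $(y,z)$ to the solution of

$$
Y_t=\zeta+\int_t^sf(u,y_u,z_u)\,du-\int_t^sZ_u\,dW_u,\qquad t\in I.
$$

Recall the energy inequality. If $\phi\ge0$ is adapted and $\mathbb E_t\int_t^s\phi_u\,du\le c$ for all $t\in I$, then $\mathbb E_t(\int_t^s\phi_u\,du)^2\le2c^2$. For $\phi=|f(\cdot,y,z)|$ we may take $c=C\varepsilon$. Hence

$$
|Y|\le M+C\varepsilon,\qquad \mathcal E_Z(I)\le C\varrho(\tau)^2+C\varepsilon^2 .
$$

For two inputs, (i) and the Cauchy–Schwarz inequality give

$$
\mathbb E_t\int_t^s|f(u,y_u,z_u)-f(u,y'_u,z'_u)|\,du\le C\varepsilon\sup_u\|y_u-y_u'\|_\infty+C\sqrt\varepsilon\,\mathcal E_{z-z'}(I)^{1/2}.
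$$

By the energy inequality, the map has Lipschitz constant $C\sqrt\varepsilon$. Choose first $\varepsilon$ and then $\tau$ small. The map is then a contraction of the space into itself, and its fixed point extends the solution to $[(s-\tau)^+,T]$. The extension is bounded, so Lemma 2.3 again gives $|Y|\le M$. Since $\tau$ does not depend on $s$, we reach time $0$ in finitely many steps. This proves (a).

Estimate (1.4) follows from (2.3) and (2.6) with $a=t$ and $b=s$. If $\varrho(\delta)\le L\sqrt\delta$, it reads

$$
\mathbb E_t\,\frac1\delta\int_t^{t+\delta}|Z_u|^2du\le C(L^2+1).
$$

As $\delta\to0$, the left side converges to $|Z_t|^2$ in $L^1(dt\times P)$. This proves (b). ∎

**Remark 2.8.** Conditions (ii) and (iii) were used only through the quadratic growth of $f$ and the conclusions of Lemma 2.3. Theorem 2.6 therefore holds for any system that has these properties and satisfies (i) and (iv).

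### 2.4. Examples

The first two examples concern the data, and the last two concern the generator.

**Example 2.9.** Let $f$ be deterministic. Let $\xi\in\mathbb D^{1,2}$ satisfy $\mathbb E_\theta|D_\theta\xi|^2\le L^2$ for all $\theta$. By (2.2), condition (iv) holds with $\varrho(\delta)=L\sqrt{2\delta}$. Under (i)–(iii) and for bounded $\xi$, this proves (1.5).

**Example 2.10.** Let $dX_t=B(t,X)\,dt+\Sigma(t,X)\,dW_t$, with $X_0$ deterministic. Assume that $B$ and $\Sigma$ are bounded, nonanticipative and Lipschitz in the path for the supremum norm. The matrix $\Sigma$ may be degenerate.

The processes $X$ and $X^{ab}$ agree up to time $a$, and they have the same noise after time $b$. The boundedness of the coefficients and Gronwall's lemma give

$$
\mathbb E_a\sup_t|X_t-X_t^{ab}|^2\le C(b-a).
$$

Let $\xi=g(X)$ and $f=F(t,X,y,z)$. Suppose that $g$ and $F/(1+|z|^2)$ have a bounded modulus of continuity $\varpi$ in the path. Then (iv) holds with $\eta=\varpi(\sup_t|X_t-X_t^{ab}|)$. If they are Lipschitz in the path, then $\varrho(\delta)=C\sqrt\delta$, and $Z$ is bounded.

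In the Markovian case with Lipschitz data, part (c) bounds the spatial Lipschitz constant of $u(t,x)=Y_t^{t,x}$. The bound uses no ellipticity.

**Example 2.11.** Suppose that $n$ players add the drifts $\alpha^1,\dots,\alpha^n$ to $W$, and that player $i$ pays $\xi^i+\frac12\int_0^T|\alpha^i_t|^2dt$. The Nash system of this game has $\alpha^i=-Z^i$ and

$$
f^i(z)=\tfrac12|z^i|^2-z^i\cdot\sum_jz^j .
$$

Since $|f^i|\le C|z^i||z|$, conditions (i)–(iii) hold with the vectors $\pm e_i$, where $e_1,\dots,e_n$ is the canonical basis.

**Example 2.12.** Write $z^i=(\mu^i,\nu^i)\in\mathbb R\times\mathbb R^{d-1}$, and let $\alpha_1,\dots,\alpha_n>0$ have sum $1$. Radner equilibria of exponential investors who can trade only the risk $W^1$ are described in [16, 27] by

$$
f^i(z)=\tfrac12\lambda^2-\lambda\mu^i-\tfrac12|\nu^i|^2,\qquad\lambda=\sum_j\alpha_j\mu^j. \tag{2.7}
$$

Condition (i) is clear. We have $-f^i\le\frac12|z^i|^2$ and $\sum_i\alpha_if^i\le0$. So (iii) holds with the vectors $-e_1,\dots,-e_n$ and $(\alpha_1,\dots,\alpha_n)$. Also $|f^i-f^n|\le C|z^i-z^n||z|$, so (ii) holds in the coordinates $(Y^1-Y^n,\dots,Y^{n-1}-Y^n,Y^n)$.

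Thus the equilibrium system has a unique bounded solution for all bounded endowments of the kinds in Examples 2.9 and 2.10. There is no restriction on their size or on $T$.

## 3. The Malliavin calculus for quadratic systems

Once $Z$ is bounded, the equation agrees with a Lipschitz one along its solution, and the method of [11] becomes available. For simplicity we take the generator deterministic.

**Assumption 3.1.** Fix $p\ge2$.

(i) The generator $f$ is deterministic and satisfies (i)–(iii) of Assumption 2.1. It is differentiable in $(y,z)$, and its derivative is Lipschitz on bounded sets, uniformly in $t$.

(ii) The terminal value is bounded and belongs to $\mathbb D^{1,2p}$. Each $D_\theta\xi$ belongs to $\mathbb D^{1,p}$. For all $\theta,\theta',u$,

$$
\mathbb E_\theta|D_\theta\xi|^2\le L^2, \tag{3.1}
$$

$$
\|D_\theta\xi\|_{2p}+\|D_uD_\theta\xi\|_p\le L,\qquad\|D_\theta\xi-D_{\theta'}\xi\|_p\le L|\theta-\theta'|^{1/2}. \tag{3.2}
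$$

Moment conditions of the type (3.2) are those of [11].

**Theorem 3.1.** *Under Assumption 3.1, the process $Z$ has a version that satisfies (1.3) for all $s,t\in[0,T]$.*

*Proof.* By Theorem 2.6 and Example 2.9, $Y$ and $Z$ are bounded. Multiplying $f$ by a cutoff function, we may assume that its derivative in $(y,z)$ is bounded and Lipschitz. Let $(U^\theta,V^\theta)$ solve, for each component of $D$,

$$
U_t=D_\theta\xi+\int_t^T\big(\partial_yf(r,Y_r,Z_r)U_r+\partial_zf(r,Y_r,Z_r)V_r\big)dr-\int_t^TV_r\,dW_r .
$$

By [6, Proposition 5.3], $U^\theta_t=D_\theta Y_t$ for $t\ge\theta$, and $U_t^t$ is a version of $Z_t$.

Write $N_q(U,V)=\|\sup|U|+(\int|V|^2dr)^{1/2}\|_q$, taken over the interval on which the equation is considered. We use the following estimate from [3, Proposition 3.2]. If $(U,V)$ solves a BSDE whose generator is bounded by $\phi_r+C(|U_r|+|V_r|)$, and if $\sup|U|\in L^q$, then

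$$
N_q(U,V)\le C\Big\|\,|U_T|+\int\phi_r\,dr\Big\|_q. \tag{3.3}
$$

Fix $s<t$ and let $(U,V)=(U^s,V^s)$. Then $N_{2p}(U,V)\le C$, and

$$
Z_t-Z_s=(U^t_t-U_t)+(\mathbb E_sU_t-U_s)+(U_t-\mathbb E_sU_t).
$$

By (3.3) and (3.2), the first term has $L^p$ norm at most $C\sqrt{t-s}$. So does the second, by the equation for $U$ and the Cauchy–Schwarz inequality.

The third term equals $\mathbb E(U_t-U_t^{st}\mid W)$. On $[t,T]$, estimates (3.3) and (2.2) give

$$
N_{2p}(Y-Y^{st},Z-Z^{st})\le C\|\xi-\xi^{st}\|_{2p}\le C\sqrt{t-s}.
$$

On the same interval, (3.3) applies to $(U-U^{st},V-V^{st})$ with

$$
\phi=C\big(|Y-Y^{st}|+|Z-Z^{st}|\big)\big(|U^{st}|+|V^{st}|\big).
$$

The Cauchy–Schwarz inequality gives $\|\int_t^T\phi_r\,dr\|_p\le C\sqrt{t-s}$. By (2.2), $\|D_s\xi-(D_s\xi)^{st}\|_p\le C\sqrt{t-s}$. Hence $\|U_t-U_t^{st}\|_p\le C\sqrt{t-s}$, which completes the proof. ∎

## 4. An explicit scheme

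Let $\pi=\{0=t_0<\dots<t_m=T\}$ be a partition with steps $\Delta_i=t_{i+1}-t_i$, mesh $|\pi|$ and Brownian increments $\Delta W_i$. Let $\Pi_R$ be the projection onto the ball of radius $R$. As in the scalar case [13, 4], we truncate the generator:

$$
f^R(t,y,z)=f(t,\Pi_My,\Pi_Rz).
$$

Starting from an approximation $Y^\pi_m=\xi^\pi\in L^2(\mathcal F_T)$ of $\xi$, define

$$
Z_i^\pi=\frac1{\Delta_i}\mathbb E_{t_i}\big(Y^\pi_{i+1}\Delta W_i^\top\big),\qquad
Y_i^\pi=\mathbb E_{t_i}Y^\pi_{i+1}+\Delta_i\,f^R\big(t_i,\mathbb E_{t_i}Y^\pi_{i+1},Z_i^\pi\big). \tag{4.1}
$$

We do not discuss the computation of the conditional expectations.

**Theorem 4.1.** *Let Assumption 3.1 hold with $p=2$. Suppose also that $|f(t,y,z)-f(s,y,z)|\le K(1+|z|^2)|t-s|^{1/2}$ for $|y|\le M$. There are constants $R_0$ and $C$ such that, for $R\ge R_0$ and $CR^2|\pi|\le1$,*

$$
\max_i\mathbb E|Y_{t_i}-Y_i^\pi|^2+\sum_{i=0}^{m-1}\mathbb E\int_{t_i}^{t_{i+1}}|Z_t-Z_i^\pi|^2dt\le e^{CR^2}\big(|\pi|+\mathbb E|\xi-\xi^\pi|^2\big).
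$$

*Proof.* Let $R_0\ge1$ be a bound for $|Z|$. Then $(Y,Z)$ solves the equation with generator $f^R$. This generator has Lipschitz constant $CR^2$ in $y$ and $CR$ in $z$. Put

$$
\bar Y_i=\mathbb E_{t_i}Y_{t_{i+1}},\qquad \bar Z_i=\Delta_i^{-1}\mathbb E_{t_i}(Y_{t_{i+1}}\Delta W_i^\top).
$$

Since $f(t,Y_t,Z_t)$ is bounded, $\bar Z_i$ differs from $\Delta_i^{-1}\mathbb E_{t_i}\int_{t_i}^{t_{i+1}}Z_t\,dt$ by at most $C\sqrt{\Delta_i}$. With Theorem 3.1 we obtain

$$
\|Y_t-\bar Y_i\|_2+\|Z_t-\bar Z_i\|_2\le C\sqrt{\Delta_i},\qquad t_i\le t\le t_{i+1}. \tag{4.2}
$$

Consequently $Y_{t_i}=\bar Y_i+\Delta_if^R(t_i,\bar Y_i,\bar Z_i)+r_i$, with $\|r_i\|_2\le CR^2\Delta_i^{3/2}$.

Let $\epsilon_i=Y_{t_i}-Y_i^\pi$ and $\zeta_i=\bar Z_i-Z_i^\pi$. Then

$$
|\epsilon_i|\le(1+CR^2\Delta_i)\,|\mathbb E_{t_i}\epsilon_{i+1}|+CR\Delta_i|\zeta_i|+|r_i| .
$$

Bessel's inequality gives $\Delta_i|\zeta_i|^2\le\operatorname{Var}_{t_i}(\epsilon_{i+1})$. Square the bound on $|\epsilon_i|$ using

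$$
(x+y)^2\le(1+\gamma\Delta_i)x^2+\frac{2}{\gamma\Delta_i}\,y^2,
$$

which holds when $\gamma\Delta_i\le1$. Taking $\gamma$ to be a large multiple of $R^2$, we get

$$
\mathbb E|\epsilon_i|^2+\tfrac12\Delta_i\,\mathbb E|\zeta_i|^2\le(1+CR^2\Delta_i)\,\mathbb E|\epsilon_{i+1}|^2+CR^2\Delta_i^2 .
$$

The discrete Gronwall lemma and (4.2) finish the proof. ∎

**Remark 4.2.** Any fixed $R\ge R_0$ gives order $1/2$. Knowledge of $R_0$ is not needed if one lets $R\to\infty$ with $R^2=o(\log(1/|\pi|))$. Every order below $1/2$ is then attained.

## 5. A system with infinitely many solutions

We now show that condition (iv) cannot be dropped from Theorem 2.6, and that (3.1) cannot be replaced by moment bounds.

**Theorem 5.1.** *Consider the system (2.7) with $n=d=2$, $\alpha_1=\alpha_2=\frac12$ and $T=1$. There is a bounded terminal value $\xi\in\bigcap_{k,p}\mathbb D^{k,p}$, satisfying (3.2) for every $p$, for which (1.1) has infinitely many bounded solutions.*

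*Proof.* For $y\in\mathbb R^2$ write $\bar y=(y^1+y^2)/2$ and $\hat y=y^1-y^2$.

*Step 1. Two explicit solutions.* Let $\zeta$ be a bounded terminal value for an interval $[r,s]$. If $\zeta$ depends only on $\mathcal F_r$ and on the increments of $W^2$ in $[r,s]$, then

$$
Y^i_t=-\log\mathbb E_te^{-\zeta^i} \tag{5.1}
$$

is a bounded solution on $[r,s]$, with $\mu=0$. If $\zeta$ depends only on $\mathcal F_r$ and on the increments of $W^1$ in $[r,s]$, then

$$
\bar Y_t=-\log\mathbb E_te^{-\bar\zeta},\qquad\hat Y_t=\frac{\mathbb E_t(e^{-\bar\zeta}\hat\zeta)}{\mathbb E_te^{-\bar\zeta}} \tag{5.2}
$$

is a bounded solution, with $\nu=0$. Both claims follow from Itô's formula. In the second case the system reads $d\bar Y=\lambda\,dW^1+\frac12\lambda^2dt$ and $d\hat Y=\hat\mu\,(dW^1+\lambda\,dt)$.

*Step 2. The terminal value.* Let $t_k=1-1/k$ for $k\ge1$. Rescale a fixed smooth bump to obtain functions $\phi_k$ and $\phi_k'$ of unit $L^2$ norm, supported in the first and second half of $[t_k,t_{k+1}]$ respectively. Then

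$$
G_k=\int\phi_k\,dW^1,\qquad H_k=\int\phi'_k\,dW^2
$$

are independent standard Gaussian variables.

Put $A=48$ and $p_0=e^{-A}/4$, and define $c$ by $P(H_1\ge c)=p_0$. Choose smooth functions $\beta,\beta_0:\mathbb R\to[0,1]$, both vanishing near $-\infty$, such that

$$
\{\beta=1\}=[c,\infty),\qquad\beta_0=1\text{ on }\{\beta>0\},\qquad q:=\mathbb E\beta_0(H_1)\le2p_0 .
$$

Choose a smooth odd function $\psi$ with $|\psi|\le A$ and $\psi=A$ on $[\frac12,\infty)$. For $|x|\le A$ define

$$
\Phi^1(x,v)=-\log\frac{e^{-x}(1-\beta_0(v))+\beta_0(v)-q}{1-q},\qquad\Phi^2(x,v)=\Phi^1(-x,v).
$$

The numerator is at least $e^{-A}-q>0$. So $\Phi=(\Phi^1,\Phi^2)$ is smooth and bounded, with bounded derivatives. It vanishes if $x=0$ or $\beta_0(v)=1$, and

$$
\mathbb Ee^{-\Phi^1(x,H_1)}=e^{-x},\qquad\mathbb Ee^{-\Phi^2(x,H_1)}=e^{x}. \tag{5.3}
$$

Set

$$
\chi_k=\prod_{j<k}\beta(H_j),\qquad\xi_k=\Phi\big(\chi_k\psi(G_k),H_k\big),\qquad\xi=\sum_{k\ge1}\xi_k .
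$$

Let $N$ be the first index $k$ with $\beta(H_k)=0$, which is a.s. finite. Then $\xi_k=0$ for $k\ne N$, so $\xi$ is bounded.

Each Malliavin derivative of $\xi_k$, together with its derivatives in the time parameters, is bounded by a constant times a power of $k$. It vanishes unless $\beta_0(H_j)=1$ for all $j<k$, an event of probability at most $q^{k-1}$. Summing over $k$ gives $\xi\in\bigcap_{k,p}\mathbb D^{k,p}$ and (3.2).

*Step 3. Reduction to a planar map.* For small vectors $y_k\in\mathbb R^2$, we look for a solution with

$$
Y_{t_k}=\sum_{j<k}\xi_j+y_k\mathbf 1_{\{\chi_k=1\}}. \tag{5.4}
$$

Start from (5.4) at time $t_{k+1}$. Solve backward by (5.1) on the second half of $[t_k,t_{k+1}]$, and by (5.2) on the first half. Write $x=\chi_k\psi(G_k)$.

On $\{\chi_k<1\}$, formula (5.3) gives the value $\sum_{j<k}\xi_j+(x,-x)$ at the midpoint. Since $\psi$ is odd, (5.2) then gives $\sum_{j<k}\xi_j$ at time $t_k$, as required.

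On $\{\chi_k=1\}$ we have $\sum_{j<k}\xi_j=0$. Moreover, $\chi_{k+1}=1$ exactly when $H_k\ge c$, and in that case $\xi_k=0$. With $y=y_{k+1}$, the value at the midpoint is therefore $(-\log a_1,-\log a_2)$, where

$$
a_1=e^{-x}+p_0(e^{-y^1}-1),\qquad a_2=e^{x}+p_0(e^{-y^2}-1).
$$

The value at time $t_k$ is $F(y)$, where, with $x=\psi(G_1)$,

$$
\bar F(y)=-\log\mathbb E\sqrt{a_1a_2},\qquad\hat F(y)=\frac{\mathbb E\big(\sqrt{a_1a_2}\,\log(a_2/a_1)\big)}{\mathbb E\sqrt{a_1a_2}} .
$$

So every sequence near $0$ with $y_k=F(y_{k+1})$ defines a bounded solution on $[0,1)$ with $Y_0=y_1$. For $t\ge t_{N+1}$ it satisfies $Y_t=\xi$ and $Z_t=0$. Hence it is a bounded solution on $[0,1]$.

*Step 4. The origin is a saddle point.* The map $F$ is smooth near $0$, and $F(0)=0$. To first order in $y$,

$$
\log a_1=-x-p_0e^xy^1,\qquad\log a_2=x-p_0e^{-x}y^2 .
$$

The law of $x$ is symmetric. It follows that $DF(0)$ is diagonal in the coordinates $(\bar y,\hat y)$, with entries

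$$
\lambda_1=p_0\,\mathbb E\cosh x\in(0,\tfrac14],\qquad\lambda_2=p_0\,\mathbb E(\cosh x-x\sinh x).
$$

Since $P(|x|=A)\ge\frac12$ and $\sinh A\ge e^A/4$, we have $\lambda_2\le\frac14-\frac A{32}<-1$.

Thus $F$ is a local diffeomorphism with a hyperbolic fixed point that has one expanding direction. By the unstable manifold theorem [17, Section 6.2], there is a curve of points $y_1$ whose backward orbits $y_{k+1}=F^{-1}(y_k)$ stay near $0$. Each point of this curve gives a bounded solution with $Y_0=y_1$. ∎
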